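\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Tr}[1]{\left\langle#1\right\rangle}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{Bulk Universality for Real and Complex Non-Hermitian Matrices with Finite Variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

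\begin{abstract}
We prove that the local eigenvalue statistics in the bulk are universal for every $N\times N$ matrix with independent and identically distributed entries of mean zero and variance one. Nothing else is assumed about the distribution, which may be real or complex. We also obtain the local circular law in the bulk under the same hypothesis. The proof combines a fourth order comparison that leaves the tail of the distribution in place with a new treatment of Gauss-divisible matrices.
\end{abstract}

\section{Introduction}
On the scale of the whole spectrum, the eigenvalues of a matrix with independent and identically distributed (i.i.d.) entries obey the circular law as soon as the entries have mean zero and variance one \cite{TVesd}. The bulk universality conjecture says that the distribution of the entries is also forgotten on the scale $N^{-1/2}$ of the eigenvalue spacing. In this paper we prove it under the hypothesis of the circular law.

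Tao and Vu \cite{TV4} proved universality when four moments agree with those of a Gaussian. Maltsev and Osman \cite{MO} removed the moment matching for complex entries with all moments finite. Real entries with all moments finite were treated by Osman \cite{Oreal} and, away from the real axis, by Dubova and Yang \cite{DY}. The weakest moment condition known to us is that of Osman \cite{Osparse}, who needs $4+\epsilon$ moments and complex entries with $\E\xi^2=0$. For Wigner matrices, Aggarwal \cite{Agg} reached $2+\epsilon$ moments.

Like these works we follow the three-step strategy of \cite{EPRSY}:
\begin{enumerate}
\item a priori bounds on the resolvent;
\item universality after adding a Gaussian matrix of small variance $t$;
\item removal of the Gaussian matrix.
\end{enumerate}
Each step needs a new argument when only the variance is finite.

In the third step, the moments that one would like to match may be infinite, and there may be $N^{1-o(1)}$ matrix entries of size one or more, so that truncation is not available. We observe that the tail need not be touched. Adding a Gaussian of variance $t$ changes $\E f(\xi)$ by about $\frac t2\E f''(\xi)$, and this equals $\frac t2f''(0)$ up to $O(t\|f''''\|_\infty\E\xi^2)$. The main term can be cancelled by altering the law on a compact set. Hence every law with finite variance is at distance $O(t)$ from a Gauss-divisible law in the Zolotarev metric of order four. This is a version, for heavy tails, of the reverse heat flow of \cite{EPRSY} and of the matching lemma of \cite{EYY}.

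To use it we need resolvent bounds that are uniform in the value of one entry. We get them from lower tail estimates for positive quadratic forms, which do not see large entries (see \cite{RV} for a related approach to delocalisation), and from a comparison that bootstraps in the scale as in \cite{KY}.

For the second step, \cite{MO,Oreal,DY} analyse exact formulas coming from a partial Schur decomposition. This requires local laws for products of resolvents, and \cite{Oreal} is stated for matrices of bounded norm. We argue differently. We set aside $N^{3/5}$ well chosen rows and restrict them to the kernel of the others. What results is, up to small errors, the determinant of a pencil of two independent Gaussian matrices. Sampling rows was used by Tao and Vu \cite{TVlsv} to study the least singular value, and Gaussian pencils were studied by Krishnapur \cite{Kri}. For a real matrix near a non-real point we first replace a little of the real noise by complex noise. This rests on the decorrelation of resolvents at distinct points, which for light tails goes back to \cite{CES}.

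\section{Main Results}
Let $\F$ be $\R$ or $\C$. An $\F$-Ginibre matrix has i.i.d.\ entries distributed as $N^{-1/2}$ times a standard $\F$-Gaussian. We write $\Tr{\cdot}$ for the trace divided by the dimension. For an $N\times N$ matrix $Y$, $w\in\C$ and $\eta>0$ let
\[
\mc H_w=\begin{pmatrix}0&Y-w\\(Y-w)^*&0\end{pmatrix},\qquad
G_w(\eta)=(\mc H_w-i\eta)^{-1}=\begin{pmatrix}i\eta H_w&H_w(Y-w)\\(Y-w)^*H_w&i\eta\wt H_w\end{pmatrix},
\]
where $H_w=((Y-w)(Y-w)^*+\eta^2)^{-1}$ and $\wt H_w=((Y-w)^*(Y-w)+\eta^2)^{-1}$. Set $g_w(\eta)=\eta\Tr{H_w}$, so that $\Tr{G_w}=ig_w$. A superscript, as in $g^A_w$, indicates the matrix. If $\lambda_i$ are the eigenvalues of $Y$, the local process at $z$ is
\[
\Xi_N=\Xi_N(Y,z)=\sum_{i=1}^N\delta_{\sqrt N(\lambda_i-z)}.
\]
We write $\Xi_N(f)=\int f\,d\Xi_N$ and $f_R=f(\cdot/R)$.

Let $\Xi_\F$ be the limit in distribution of the local process of an $\F$-Ginibre matrix at $z=0$. The process $\Xi_\C$ has correlation functions \cite{Gin}
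\[
\rho^{(k)}_{GinUE}(\mathbf z)=\det\Big[\frac1\pi e^{-\frac12(|z_j|^2+|z_l|^2)+\bar z_jz_l}\Big]_{j,l=1}^k .
\]
The process $\Xi_\R$ is the Pfaffian process of \cite{FN,BS}, which we regard as a point process on $\C$ that is symmetric under conjugation. Both kernels are locally bounded, so by Hadamard's inequality the number of points in a bounded set has exponential moments. Both processes are therefore determined by their correlation measures.

Our first result concerns $Y=A+\sqrt t\,\Gamma$, where $A$ is a random matrix over $\F$ and $\Gamma$ is an independent $\F$-Ginibre matrix. Fix $z\in\F$ and a smooth $f^0$, supported in the unit disc, with $\int f^0=\pi$. We assume the following for large $N$.

\paragraph{A1:} There are $c,C>0$ such that, for each $\eta\in[N^{-1/2},1]$, both $g^A_z(\eta)$ and $g^Y_z(\eta)$ lie in $[c,C]$ with probability at least $1-N^{-1}$.

\paragraph{A2:} With $R=N^{1/100}$, for every fixed $\epsilon>0$ we have $\P(|R^{-2}\Xi_N(f^0_R)-1|>\epsilon)\le N^{-1}$.

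\begin{theorem}\label{thm1}
Let $N^{-1/100}\le t\le1$ and assume A1 and A2. Then $\Xi_N(Y,z)\to\Xi_\F$ in distribution. Moreover, for every $r>0$ there are events $\mc E_N$ of probability $1-O(N^{-c})$ such that
\begin{equation}\label{eq:UI}
\sup_N\E\big[1_{\mc E_N}\,\Xi_N(\{|\zeta|\le r\})^p\big]<\infty\qquad\text{for all }p.
\end{equation}
\end{theorem}

Now let $\xi$ be a complex random variable with
\[
\E\xi=0,\qquad \E|\xi|^2=1 .
\]
If $\xi$ is supported on a line through the origin, we multiply it by a phase to make it real, and put $\F=\R$. Otherwise we put $\F=\C$. Let $\xi_{ij}$ be independent copies of $\xi$ and let
\begin{equation}\label{eq:X}
X=D+N^{-1/2}(\xi_{ij})_{i,j=1}^N,
\end{equation}
where $D$ is a deterministic matrix over $\F$ with rank $o(N)$ and norm $N^{O(1)}$. The main case is $D=0$. A matrix $D$ of rank one allows the entries to have any mean in $\F$.

\begin{theorem}\label{thm2}
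Fix $z$ with $|z|<1$. Let $\Xi=\Xi_\R$ if $\F=\R$ and $z$ is real, and $\Xi=\Xi_\C$ in all other cases. Then $\Xi_N(X,z)\to\Xi$ in distribution, and for every $k\ge1$ and $f\in C_c(\C^k)$,
\[
\lim_{N\to\infty}\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}f\big(\sqrt N(\lambda_{i_1}-z),\dots,\sqrt N(\lambda_{i_k}-z)\big)=\int_{\C^k}f\,d\rho^{(k)},
\]
where $\lambda_i$ are the eigenvalues of $X$ and $\rho^{(k)}$ is the $k$-point correlation measure of $\Xi$.
\end{theorem}

In the real case the mixed correlation functions of real and non-real eigenvalues converge too. Indeed $\Xi_\R$ is simple, so by conjugation symmetry an eigenvalue that approximates one of its real points is real.

Along the way we prove a local circular law. Such laws are due to Bourgade, Yau and Yin \cite{BYY} for subexponential entries, and to G\"otze, Naumov and Tikhomirov \cite{GNT} under $4+\epsilon$ moments. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-K})$ for every $K$.

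\begin{theorem}\label{thm3}
Fix $|z|<1$, $f\in C_c^\infty(\C)$ and $\epsilon>0$, and let $1\le R=o(\sqrt N)$. With overwhelming probability, $\Xi_N=\Xi_N(X,z)$ satisfies
\[
\Big|\Xi_N(f_R)-\frac{R^2}\pi\int f\Big|\le\epsilon R^2+N^\epsilon .
\]
\end{theorem}

Theorem \ref{thm2} uses no moment beyond the one that normalises the matrix. We give no rate of convergence, and we do not consider the edge or infinite variance. Theorem \ref{thm1} needs no bound on $\|A\|$ and no estimate for products of resolvents. On the other hand, \cite{MO,Oreal,Osparse} reach much smaller $t$ under their stronger assumptions.

\section{Preliminaries}
We write $Z\prec\theta$, or $Z=O_\prec(\theta)$, if $\|Z\|_{L^p}\le C_{p,\delta}N^\delta\theta$ for all $p\ge1$ and $\delta>0$. Such bounds are always uniform in the parameters involved, so they can be integrated. They imply $|Z|\le N^\delta\theta$ with overwhelming probability, and the converse holds for polynomially bounded $Z/\theta$. Let $E_1,E_2$ be the projections onto the two blocks of $\C^{2N}$. Put
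\[
|G_w(\eta)|=(\mc H_w^2+\eta^2)^{-1/2},\qquad L_w(\eta)=\log|\det(\mc H_w-i\eta)|.
\]
The matrices $|G|$ and $\Im G=\eta\diag(H,\wt H)$ are block diagonal, and $\partial_\eta L_w=2Ng_w$. We denote by $Y^x$ the matrix $Y$ with its $(i,j)$ entry replaced by $x\in\C$.

\begin{lemma}\label{lem:det}
Let $0<\eta\le\eta'$.
\begin{enumerate}
\item[(i)] $\frac\eta{\eta'}\Im G(\eta')\le\Im G(\eta)\le\frac{\eta'}\eta\Im G(\eta')$ and $|G(\eta')|\le|G(\eta)|\le\frac{\eta'}\eta|G(\eta')|$.
\item[(ii)] If $\eta\le1$ then $|G(\eta)|\le C+C\sum_{l\ge0:\,2^l\eta\le1}\Im G(2^l\eta)$. Also $|G_{ab}|^2\le|G|_{aa}|G|_{bb}$ and $|(G^2)_{ab}|\le\eta^{-1}\max_c\Im G_{cc}$.
\item[(iii)] If $|w-w'|\le\eta/2$ then $H_w\le2H_{w'}$ and $|G_w|\le2|G_{w'}|$.
\item[(iv)] A perturbation of rank one changes $g$ by at most $(N\eta)^{-1}$. For $N^{-2}\le\eta\le1$ and $|w|\le1$,
\[
\big|L_w^{Y^x}(\eta)-L_w^{Y^0}(\eta)-\log(1+|x|^2)\big|\le C\log(N+\|Y^0\|).
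\]
\item[(v)] If $y$ is row $a$ of $Y-w$, and $\wt H^{(a)}$ is $\wt H$ computed with this row set to zero, then
\[
\eta^2H_{aa}=(1+y\wt H^{(a)}y^*)^{-1},\qquad \wt H^{(a)}\ge\wt H.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (ii) follow from the spectral theorem and Cauchy--Schwarz. Part (iii) follows from $\mc H_w^2\ge\frac12\mc H_{w'}^2-|w-w'|^2$ and operator monotonicity. Part (iv) follows from the interlacing of singular values, together with the fact that the largest singular value of $Y^x-w$ is $|x|+O(1+\|Y^0\|)$. Part (v) is the Schur complement formula.
\end{proof}

Call the law of a complex random variable $x$ \emph{regular} if $\P(|x|\le M_0)\ge\frac12$ and the conditional variance given $|x|\le M_0$ is at least $\frac14$. Constants may depend on $M_0$.

\begin{lemma}\label{lem:ball}
Let $x$ be a row vector with independent regular entries and let $y$ be deterministic. For a matrix $P\ge0$ and a unit column vector $\mathbf n$,
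\begin{align}
\P\big((x+y)P(x+y)^*\le c\tr P\big)&\le Ce^{-c\tr P/\|P\|},\label{eq:ball1}\\
\P\big(|(x+y)\mathbf n|\le r\big)&\le C(r+\|\mathbf n\|_\infty).\label{eq:ball2}
\end{align}
The first bound remains true if one entry of $x$ is deterministic.
\end{lemma}
\begin{proof}
Let $J$ be the set of random coordinates with $|x_j|\le M_0$. Condition on $J$ and on the coordinates outside $J$.

For \eqref{eq:ball1} we may assume that $\tr P/\|P\|$ is large. By Hoeffding's inequality, $\sum_{j\in J}P_{jj}\ge\frac14\tr P$ except with the stated probability. The function $\|(x+y)P^{1/2}\|$ of the bounded independent variables $(x_j)_{j\in J}$ is convex and $\|P\|^{1/2}$-Lipschitz, and its second moment is at least $\frac14\sum_{j\in J}P_{jj}$. Talagrand's concentration inequality gives \eqref{eq:ball1}.

By Chebyshev's inequality, $\sum_{j\in J}|\mathbf n_j|^2\ge\frac14$ except with probability $C\|\mathbf n\|_\infty^2$. Then the real or the imaginary part of $(x+y)\mathbf n$ has conditional variance at least $\frac1{32}$, and the Berry--Esseen theorem gives \eqref{eq:ball2}.
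\end{proof}

Besides classical inequalities we use three results from the literature.
\begin{itemize}
\item \emph{Meyer's inequality} \cite[Section 1.5]{Nua}. For a standard Gaussian vector $\mathbf g\in\R^m$, a smooth $\mathbf F:\R^m\to\C^m$ and $p\ge2$,
\begin{equation}\label{eq:meyer}
\|\mathbf g\cdot\mathbf F-\operatorname{div}\mathbf F\|_{L^p}\le C_p\big\||\mathbf F|+\|\nabla\mathbf F\|_{\HS}\big\|_{L^p},
\end{equation}
with $C_p$ independent of $m$.
\item \emph{Szarek's bound} \cite{Sza}. Let $a_j/\sqrt n$ be the $j$-th smallest singular value of an $n\times n$ matrix of standard $\F$-Gaussians. Then for all $x>0$,
\begin{equation}\label{eq:szarek}
\P(a_j\le xj)\le(Cx)^{j^2}.
\end{equation}
\item \emph{The least singular value bound of Tao and Vu} \cite[Theorem 2.1]{TVcirc}. Let $Z$ have i.i.d.\ entries with a fixed complex law of finite non-zero variance. For all $K,K_1>0$ there is $K_2$ such that, for deterministic $M$ with $\|M\|\le N^{K_1}$,
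\begin{equation}\label{eq:TV}
\P\big(\|(M+Z)^{-1}\|\ge N^{K_2}\big)=O(N^{-K}).
\end{equation}
\end{itemize}

We come to the matching lemma. Identify $\C$ with $\R^2$. Let $\mu$ be the law of $\xi$ and $\Sigma$ its covariance matrix, which is positive definite on $\F$. Let $\ms I$ be the covariance matrix of a standard $\F$-Gaussian. Write $\gamma_{\ms C}$ for the centred Gaussian law with covariance $\ms C$, and $\mc L_{\ms C}=\frac12\tr(\ms C\nabla^2)$. Test functions $f$ are of class $C^4$ with bounded derivatives of orders two and four, and $|f|_4=\|\nabla^4f\|_\infty$.

\begin{lemma}\label{lem:match}
There are $t_0>0$ with $2t_0\ms I\le\Sigma$, centred laws $\nu_t$ on $\F$ for $0\le t\le t_0$ with $\nu_0=\mu$, and centred laws $\beta_\epsilon$ on $\F$ of covariance $\epsilon\Sigma$ for $0<\epsilon\le\frac14$, with the following property. For covariance matrices $\ms C,\ms C'$ on $\R^2$ with $\tr\ms C\le t$ and $\tr\ms C'\le1$,
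\begin{align}
(\nu_t*\gamma_{\ms C})(f)&=\mu(f)+\mc L_{\ms C-t\ms I}f(0)+O(t|f|_4),\label{eq:match1}\\
(\beta_\epsilon*\gamma_{\ms C'})(f)&=\mu(f)+\mc L_{\ms C'-(1-\epsilon)\Sigma}f(0)+O_\epsilon(|f|_4).\label{eq:match2}
\end{align}
The laws $\nu_t$ are mixtures of two fixed laws.
\end{lemma}
\begin{proof}
Let $\ms B$ be a covariance matrix on $\F$ such that $\Sigma-\ms B$ is positive definite on $\F$. On real polynomials $P$ on $\F$ of degree at most three, define
\[
\ell(P)=\int_{|x|\le M}P\,d\mu-\mc L_{\ms B}P(0).
\]
As $M\to\infty$ we have $\ell((a+b\cdot x)^2)\to a^2+b\cdot(\Sigma-\ms B)b$. Fix $M$ so large that this quadratic form in $(a,b)$ is positive definite. A non-negative polynomial of degree at most three has degree at most two, and is a sum of squares of affine functions. Hence $\ell(P)>0$ whenever $P\ge0$ and $P\ne0$.

It follows that $\ell$ lies in the convex cone generated by the point evaluations. Otherwise a separating hyperplane would give $P\neq0$ with $P\ge0$ and $\ell(P)\le0$. So $\ell$ is integration against a finitely supported positive measure. Let $\mu^{\ms B}$ be the sum of this measure and the restriction of $\mu$ to $\{|x|>M\}$. It is a centred law of covariance $\Sigma-\ms B$. Since $\mu^{\ms B}-\mu$ has compact support, Taylor's theorem gives
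\begin{equation}\label{eq:back}
\mu^{\ms B}(f)=\mu(f)-\mc L_{\ms B}f(0)+O_{\ms B}(|f|_4).
\end{equation}
Next, let $x$ have a centred law $\nu$ with variance at most one, and let $y\sim\gamma_{\ms C}$ be independent, with $\tr\ms C\le1$. Expanding $\mc L_{\ms C}f$ to first order at the origin gives
\begin{equation}\label{eq:heat}
(\nu*\gamma_{\ms C})(f)-\nu(f)=\int_0^1\E\,\mc L_{\ms C}f(x+\sqrt s\,y)\,ds=\mc L_{\ms C}f(0)+O(|f|_4\tr\ms C).
\end{equation}
Take $\nu_t=(1-t/t_0)\mu+(t/t_0)\mu^{t_0\ms I}$ and $\beta_\epsilon=\mu^{(1-\epsilon)\Sigma}$, and combine \eqref{eq:back} with \eqref{eq:heat}.
\end{proof}

\section{Gaussian Perturbations}\label{sec:gauss}
In this section $Y=B+\Gamma$, where $B$ is deterministic and $\Gamma$ has i.i.d.\ centred Gaussian entries with
\[
\E|\Gamma_{ij}|^2=v/N,\qquad \E\Gamma_{ij}^2=u/N,\qquad N^{-1/100}\le v\le1 .
\]
Write $M(\omega)=G^B_w(\omega)$ and $h(\omega)=\Tr{H^B_w(\omega)}$. The function
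\[
\psi(\omega)=1-\eta/\omega-vh(\omega)
\]
is increasing and has a unique zero $\omega_*\in[\eta,\eta+1]$. We assume that, for a constant $c_0>0$,
\begin{equation}\label{eq:bulk}
vh(c_0v)\ge1 .
\end{equation}
Then $\omega_*\ge c_0v$, and so $\omega_*\ge cv(1+\eta)$. Since $\psi'\ge\eta/\omega^2+2v\omega h^2$, and $\eta/\omega+vh\ge\frac19$ for $\omega\le3\omega_*$, we have
\begin{equation}\label{eq:psi}
\psi'\ge c/(1+\eta)\qquad\text{on }[\omega_*/3,3\omega_*].
\end{equation}
Let $W$ be the Hermitisation of $\Gamma$ and $\mc S[P]=2\Tr{PE_2}E_1+2\Tr{PE_1}E_2$, so that $\mc S[G]=ig$. For deterministic $P$,
\begin{align}
\E\,WPW&=v\mc S[P]+N^{-1}(uE_1P^TE_2+\bar uE_2P^TE_1),\label{eq:cov1}\\
\E\,WPW^T&=u\mc S[P]+N^{-1}v(E_1P^TE_2+E_2P^TE_1)\qquad(u\in\R).\label{eq:cov2}
\end{align}

\begin{lemma}\label{lem:gauss}
Assume \eqref{eq:bulk} and fix $\delta>0$. For $\eta\ge N^{-1+\delta}v^{-4}$ and deterministic $\|Q\|\le1$,
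\[
|\eta+vg-\omega_*|+|\Tr{(G-M(\omega_*))Q}|\prec\frac1{v^4N\eta(1+\eta)} .
\]
\end{lemma}
\begin{proof}
Write $W=N^{-1/2}\sum_\alpha\mathbf g_\alpha W_\alpha$ with standard real Gaussians $\mathbf g_\alpha$, two for each entry of $\Gamma$. Apply \eqref{eq:meyer} to $\mathbf F_\alpha=N^{-1/2}\Tr{W_\alpha GQ}$. We have
\[
|\mathbf F|\le CN^{-3/2}\|G\|_{\HS},\qquad \|\nabla\mathbf F\|_{\HS}\le CN^{-2}\|G\|_{\HS}^2,\qquad \|G\|_{\HS}^2=2Ng/\eta .
\]
By \eqref{eq:cov1}, $\operatorname{div}\mathbf F=-ivg\Tr{GQ}+O(g/(N\eta))$. Using also $g\le1/\eta$, we get
\[
\|\Tr{(W+ivg)GQ}\|_{L^p}\le C_p\|1+g\|_{L^p}/(N\eta).
\]
Use this with $QM(\omega')^2$ in place of $Q$ and integrate over $\omega'\ge\omega_0$. As $M'=iM^2$, we obtain
\begin{equation}\label{eq:sup}
\Big\|\sup_{\omega'\ge\omega_0}|\Tr{(W+ivg)GQM(\omega')}|\Big\|_{L^p}\le\frac{C_p\|1+g\|_{L^p}}{N\eta\,\omega_0}.
\end{equation}
Put $\omega=\eta+vg$. The resolvent identity reads $M(\omega)-G=M(\omega)(W+ivg)G$. So on the event $\omega\ge\omega_0$, the supremum in \eqref{eq:sup} bounds $|\Tr{(M(\omega)-G)Q}|$. For $Q=1$ this quantity equals $\omega|\psi(\omega)|/v$.

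We claim that $\omega\in[\omega_*/3,3\omega_*]$ with overwhelming probability. For $\eta\ge1$ this always holds. Suppose that it holds at $\eta'\le1$, and let $N^{-\delta/4}\eta'\le\eta\le\eta'$. By Lemma \ref{lem:det}(i), $\omega\ge cN^{-\delta/4}v$ and $g\le CN^{\delta/4}/v$ with overwhelming probability. Then \eqref{eq:sup} gives
\[
|\psi(\omega)|\prec N^{3\delta/4}/(v^2N\eta)\le N^{-\delta/4}v^2 .
\]
By \eqref{eq:psi} and monotonicity, $|\psi|\ge cv$ outside $[\omega_*/3,3\omega_*]$. The claim follows after $O(1/\delta)$ steps.

Now take $\omega_0=\omega_*/3$ in \eqref{eq:sup} and use $g\prec1/v$. With \eqref{eq:psi} this gives
\[
|\omega-\omega_*|+|\Tr{(M(\omega)-G)Q}|\prec\frac1{v^2N\eta(1+\eta)}.
\]
Finally, $\|M(\omega)-M(\omega_*)\|\le Cv^{-2}|\omega-\omega_*|$ for $\omega\ge\omega_*/3$.
\end{proof}

The next lemma is needed only for real matrices at non-real points. Let $\mc W$ be a set of points at which \eqref{eq:bulk} holds. For $w_1,w_2\in\mc W$ and $\eta_1,\eta_2\in(0,1]$, let $M_1,M_2$ be the corresponding matrices $M(\omega_*)$, and define a $2\times2$ matrix by
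\[
\ms K_{ab}=2\Tr{M_1E_{3-b}M_2^TE_a}.
\]

\begin{lemma}\label{lem:decor}
Let $u$ be real and suppose that $\|(1-u\ms K)^{-1}\|\le C$ for all these choices. Fix $\delta>0$. For $N^{-1+\delta}v^{-6}\le\eta\le1$, $w_1,w_2\in\mc W$ and large $N$,
\[
\E\Tr{|G_{w_1}(\eta)|\,|G_{w_2}(\eta)|^T}\le N^\delta v^{-3}.
\]
\end{lemma}
\begin{proof}
Let $\Theta$ be the supremum of $\E\Tr{|G_{w_1}(\eta)|Q|G_{w_2}(\eta)|^TQ^*}$ over $w_1,w_2\in\mc W$ and deterministic $\|Q\|\le1$. Let $G_j=G_{w_j}(\eta_j)$ with $\eta_j\in[\eta,1]$, and let $\|Q\|,\|Q'\|\le1$. Write each resolvent as $|G|^{1/2}O|G|^{1/2}$ with $O$ unitary. Cauchy--Schwarz and Lemma \ref{lem:det}(i) give
\begin{equation}\label{eq:two}
\E|\Tr{G_1QG_2^TQ'}|\le\Theta .
\end{equation}
Consider also a normalised trace of three resolvents, of which one or two are transposed, separated by deterministic contractions. Two of the three cyclically adjacent pairs consist of a resolvent and a transposed resolvent. Bound these two in Hilbert--Schmidt norm and the third in operator norm. The expected modulus of such a trace is then at most $\Theta/\eta$.

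With $\omega=\eta_1+vg_{w_1}(\eta_1)$, and $\omega_*$ taken at $(w_1,\eta_1)$, we have
\[
G_1=M_1-M_1(W+ivg_{w_1})G_1+i(\omega-\omega_*)M_1G_1 .
\]
Insert this in $\E\Tr{G_1QG_2^TQ'}$ and integrate by parts in $W$. The first term of \eqref{eq:cov1} cancels $ivg_{w_1}$. The second terms of \eqref{eq:cov1} and \eqref{eq:cov2} give $N^{-1}$ times traces of three resolvents of the kind just described. The first term of \eqref{eq:cov2} gives $u\E\Tr{M_1\mc S[G_1QG_2^T]G_2^TQ'}$.

We use $\|M_j\|\le C/v$ and \eqref{eq:two}. By Lemma \ref{lem:gauss} we bound $\omega-\omega_*$ and replace $G_2$ by $M_2$ in traces containing one resolvent. Setting $x_b=\E\Tr{G_1QG_2^TE_b}$, we arrive at
\[
\E\Tr{G_1QG_2^TQ'}=2u\sum_bx_b\Tr{M_1E_{3-b}M_2^TQ'}+O(\mathfrak e),\qquad \mathfrak e=v^{-2}+\frac{N^{\delta/4}\Theta}{v^5N\eta}.
\]
Taking $Q'=E_a$ gives $(1-u\ms K)x=O(\mathfrak e)$, hence $x=O(\mathfrak e)$. Since $|u|\le v$, the left side is $O(\mathfrak e/v)$ for every $Q'$.

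By Lemma \ref{lem:det}(ii), the identity $i\Im G=E_1GE_1+E_2GE_2$ and the bound $g\prec1/v$, we conclude that
\[
\Theta\le N^{\delta/4}\mathfrak e/v\le N^{\delta/4}v^{-3}+N^{-\delta/2}\Theta .
\]
As $\Theta\le\eta^{-2}$ is finite, the lemma follows.
\end{proof}

Call $B$ \emph{$\epsilon$-small} if $B=B'+B''$ with $\|B'\|_{\HS}^2\le\sqrt\epsilon N$ and $\operatorname{rank}B''\le3\sqrt\epsilon N$.

\begin{lemma}\label{lem:small}
Fix $\kappa>0$ and let $|w|\le1-\kappa$. Let $\epsilon$ be sufficiently small depending on $\kappa$, let $B$ be $\epsilon$-small and let $1-2\epsilon\le v\le1$. Then \eqref{eq:bulk} holds. The constants below do not depend on $\epsilon$ or $\delta$.
\begin{enumerate}
\item[(i)] For $N^{-1+\delta}\le\eta\le1$, $g_w(\eta)\ge2c$ with overwhelming probability.
\item[(ii)] For $\eta=N^{-1+\delta}$, $L_w(\eta)=N\Phi(w)+O_\prec(1)$, where $\Phi$ is deterministic and smooth and $\Delta\Phi=4+O(\epsilon^{1/4}+\eta)$.
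\item[(iii)] If $u=v$, $w\notin\R$ and $\epsilon$ is small depending on $w$, then the hypothesis of Lemma \ref{lem:decor} holds with $\mc W=\{w\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $B=0$ we have
\[
h=\frac1{|w|^2+\omega^2},\qquad M=h\begin{pmatrix}i\omega&-w\\-\bar w&i\omega\end{pmatrix}.
\]
For $\epsilon$-small $B$ and $\omega\ge c$, the resolvent identity shows that $M$ differs from this matrix by $O(\epsilon^{1/4}\sqrt N)$ in Hilbert--Schmidt norm. So normalised traces of one or two factors $M$ differ by $O(\epsilon^{1/4})$ from their values at $B=0$. This gives \eqref{eq:bulk} with $c_0=\sqrt\kappa/2$. By \eqref{eq:psi}, for $\eta\le1$ the zero $\omega_*$ is within $O(\epsilon^{1/4})$ of its value at $B=0$, $v=1$. Part (i) follows from Lemma \ref{lem:gauss}, since $\omega_*h(\omega_*)$ is bounded below.

For (ii), let $\Phi$ be the value of $N^{-1}L^B_w(\omega)-(\omega-\eta)^2/v$ at $\omega=\omega_*$. This is the finite-dimensional form of a formula from free probability \cite{Zho}. The $\omega$-derivative of this expression is $-2\omega\psi/v$, so $\omega_*$ is a critical point, and it is uniformly non-degenerate by \eqref{eq:psi}. Therefore $\partial_\eta\Phi=2(\omega_*-\eta)/v$. Both $\Phi-2\log\eta$ and $N^{-1}L_w(\eta)-2\log\eta$ vanish at $\eta=\infty$. Integrating Lemma \ref{lem:gauss} from $\eta$ to $\infty$ gives $L_w-N\Phi\prec1$.

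By implicit differentiation, $\Delta\Phi$ is a Lipschitz function of $v$ and of the second derivatives of $N^{-1}L^B_w(\omega)$ at $(w,\omega_*)$. These are normalised traces of two factors $M$. For $B=0$, $v=1$, $\eta=0$ we have $\omega_*^2=1-|w|^2$ and $\Phi=|w|^2-1$. This proves (ii).

For (iii) it suffices to bound $\det(1-\ms K)$ below when $B=0$ and $v=1$. Let $\omega_1,\omega_2$ be the two values of $\omega_*$. Then $c\le h(\omega_j)\le1$. With $k=h(\omega_1)h(\omega_2)$,
\[
\det(1-\ms K)=|1-kw^2|^2-(k\omega_1\omega_2)^2 .
\]
Cauchy--Schwarz gives $k(|w|^2+\omega_1\omega_2)\le\sqrt k\le1$. Hence $|1-kw^2|\ge k\omega_1\omega_2+2k(\Im w)^2$, and the determinant is at least $4k^2(\Im w)^4$.
\end{proof}

\section{Local Laws}\label{sec:local}
Fix $\kappa>0$ with $|z|<1-\kappa$, and a small $\epsilon>0$. Throughout this section $|w|\le1-\kappa$.

Consider the laws $\nu_t*\gamma_{\ms C}$ with $\tr\ms C\le t\le\min(t_0,\epsilon)$. Each has the same covariance as exactly one law $\beta_\epsilon*\gamma_{\ms C'}$, and then $1-2\epsilon\le\tr\ms C'\le1$. We call the laws of both kinds \emph{admissible}. They are centred, with variance at least $\frac34$ and uniformly integrable squares, so they are regular with a common $M_0$. By Lemma \ref{lem:match}, two admissible laws with the same covariance differ by $O(|f|_4)$ on every test function $f$.

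An \emph{admissible matrix} is $D+N^{-1/2}(x_{ij})$, where the $x_{ij}$ are independent and have admissible laws with a common covariance. In particular $X$ is admissible. The associated \emph{reference matrix} is the one with the same covariance in which all $x_{ij}$ have the law $\beta_\epsilon*\gamma_{\ms C'}$.

The reference matrix has the form $B+\Gamma$ of Section \ref{sec:gauss}, with $B$ random and independent of $\Gamma$. Each row of $B-D$ has squared norm above $\sqrt\epsilon$ with probability at most $\sqrt\epsilon$. By Hoeffding's inequality, $B$ is $\epsilon$-small except with exponentially small probability. So Lemma \ref{lem:small} applies conditionally on $B$.

\begin{lemma}\label{lem:transfer}
Fix the covariance. Let $T$ be a smooth real function of the matrix, with bounded derivatives of orders one to four and $|T(Y)|\le N^C\log(N+\|Y\|)$. Suppose that, uniformly over admissible $Y$, positions $(i,j)$ and $x\in\C$,
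\begin{equation}\label{eq:theta}
|T(Y^x)-T(Y)|+\max_{1\le r\le4}|\nabla_x^rT(Y^x)|\prec\theta .
\end{equation}
If $T_+\prec\theta$ for the reference matrix, then $T_+\prec\theta$ for all admissible matrices.
\end{lemma}
\begin{proof}
Let $p\ge5$ and $\theta'=N^\delta\theta$. Let $m<\infty$ be the supremum of $\|T(Y)_+\|_{L^p}$ over admissible $Y$. Pass from $Y$ to the reference matrix by replacing one entry at a time; every intermediate matrix is admissible. One step changes $\E T_+^p$ by $O(|f|_4)$, where $f(x)=\E\,T(Y^{D_{ij}+x/\sqrt N})_+^p$. By the chain rule, H\"older's inequality and \eqref{eq:theta},
\[
|f|_4\le CN^{-2}\sum_{r=1}^4(m+\theta')^{p-r}\theta'^r .
\]
Summing over the $N^2$ steps gives $m^p\le C\theta'(m+\theta')^{p-1}$, so $m\le C\theta'$.
\end{proof}

\begin{prop}\label{prop:entry}
Let $Y$ be admissible.
\begin{enumerate}
\item[(i)] For every $\delta>0$ and $N^{-1+\delta}\le\eta\le1$, $c\le g_w(\eta)\le C$ with overwhelming probability.
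\item[(ii)] For $N^{-2}\le\eta\le1$, the entries of $G_w(\eta)$ are $O_\prec(1+(N\eta)^{-1})$. The same holds for $Y^x$, uniformly in $x\in\C$, and for the diagonal entries of $\eta\wt H^{(a)}$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $g\ge c$ with overwhelming probability at some $\eta\ge N^{-1+\delta}$. By Lemma \ref{lem:det}(iv), $g\ge c/2$ also holds for $Y^x$. By Lemma \ref{lem:det}(v), $\eta\tr\wt H^{(a)}\ge cN/2$, while $\|\wt H^{(a)}\|\le\eta^{-2}$. Row $a$ is independent of $\wt H^{(a)}$. So \eqref{eq:ball1} gives $\eta\,y\wt H^{(a)}y^*\ge c'$, and hence $\eta H_{aa}\le C$, with overwhelming probability.

The same argument applied to columns bounds $\eta\wt H_{aa}$. It also works for columns after one row of $Y-w$ has been set to zero, because this is a perturbation of rank one that fixes one entry of each column. In particular $g\le C$. By Lemma \ref{lem:det}(i) and (ii), it remains only to prove the lower bound in (i) for every $\delta$.

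We use induction on the scale, starting from $\eta'=1$, where $\|G\|\le1$. Suppose that the diagonal bounds above hold on $[\eta',1]$ for all admissible matrices. Let $\eta\ge N^{-1+\delta}$ and $N^{-\delta/20}\eta'\le\eta\le\eta'$. By Lemma \ref{lem:det}(i) and (ii), for $Y^x$ at scale $\eta$,
\[
G_{ab}\prec N^{\delta/20},\qquad (G^2)_{ab}\prec N^{\delta/20}/\eta .
\]
A derivative of $g$ of order $r$ in $x$ is $N^{-1}$ times a bounded sum of products of one entry of $G^2$ and $r-1$ entries of $G$. Hence $T=2c-g_w(\eta)$ satisfies \eqref{eq:theta} with $\theta=N^{\delta/5}/(N\eta)\le N^{-4\delta/5}$. Lemmas \ref{lem:small}(i) and \ref{lem:transfer} give $T_+\prec\theta$. Thus $g_w(\eta)\ge c$ with overwhelming probability, with a constant $c$ that does not change from step to step.
\end{proof}

For real $f\in C_c^\infty(\C)$ define
\[
S_\eta(f)=\frac1{4\pi}\int\Delta f(\zeta)\,L_{z+\zeta/\sqrt N}(\eta)\,d^2\zeta .
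\]
Girko's formula says that $S_0(f)=\Xi_N(f)$. Below $f$ is fixed and $1\le R=o(\sqrt N)$. Note that $\|\Delta f_R\|_{L^1}=\|\Delta f\|_{L^1}$.

\begin{prop}\label{prop:S}
For admissible $Y$ and $N^{-2}\le\eta\le N^{-1}$, the function $S=S_\eta(f_R)$ satisfies, uniformly in $x\in\C$,
\begin{gather}
S(Y^x)-S(Y)\prec1,\qquad \nabla_x^rS(Y^x)\prec(N\eta)^{-r}\quad(1\le r\le4),\label{eq:Sder}\\
\Big(\Big|S-\frac{R^2}\pi\int f\Big|-C_f\epsilon^{1/4}R^2\Big)_+\prec1 .\label{eq:Slaw}
\end{gather}
\end{prop}
\begin{proof}
The first bound follows from Lemma \ref{lem:det}(iv), since $\int\Delta f_R=0$. A derivative of $L_w$ of order $r$ is a bounded sum of products of $r$ entries of $G_w$, so the second follows from Proposition \ref{prop:entry}(ii).

The same proposition gives $L_w(N^{-1+\delta})-L_w(\eta)=2N\int_\eta^{N^{-1+\delta}}g_w\prec N^\delta$ for every $\delta>0$. It is therefore enough to prove \eqref{eq:Slaw} at $\eta=1/N$. For the reference matrix it follows from this bound and Lemma \ref{lem:small}(ii). Now apply Lemma \ref{lem:transfer}, with $\theta=1$, to $T=\pm(S-\frac{R^2}\pi\int f)-C_f\epsilon^{1/4}R^2$.
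\end{proof}

\begin{lemma}\label{lem:reg}
Let $Y$ be $X$, or an admissible matrix of the form $A+\sqrt t\,\Gamma$ with $\Gamma$ an independent Ginibre matrix and $t\ge N^{-1/100}$. Then $S_0(f_R)-S_{1/N}(f_R)\prec1$. Moreover, for fixed $\delta\in(0,1)$ and $p\ge1$ there is $c>0$ such that
\[
\|S_0(f_R)-S_{N^{-1-\delta}}(f_R)\|_{L^p}=O(N^{-c}).
\]
\end{lemma}
\begin{proof}
Let $\eta\in\{N^{-1},N^{-1-\delta}\}$ and $q_w=\eta^2\tr H_w(\eta)$, so that $q_w\prec1$. Let $s_1$ be the least singular value of $Y-w$. Since $\log(1+x)\le\frac x{1+x}(1+\log(1+x))$,
\[
0\le L_w(\eta)-L_w(0)\le q_w\big(1+\log(1+\eta^2/s_1^2)\big).
\]
For any $K$ there is $K_2$ with $\P(s_1\le N^{-K_2})=O(N^{-K})$, by \eqref{eq:TV}. In the Gauss-divisible case we apply \eqref{eq:TV} conditionally on $A$, whose norm is at most a suitable power of $N$ with probability $1-O(N^{-K})$ by Markov's inequality.

Since $L_w(0)=2\sum_i\log|\lambda_i-w|$, the $L^{2p}$ norm of $L_w(\eta)-L_w(0)$ with respect to $\P\otimes|\Delta f_R|\,d^2\zeta$ is $O(N\log N)$. For large $K$, Cauchy--Schwarz shows that the exceptional events contribute at most $N^{-1}$. Hence
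\[
\|S_0(f_R)-S_\eta(f_R)\|_{L^p}\le C\log N\,\sup_w\|q_w\|_{L^p}+N^{-1}.
\]
This proves the first claim. For the second it suffices to show that $\E q_w\le N^{-\delta/2+o(1)}$.

Let $y$ be row $a$ of $Y-w$, and let $\mathbf n$ be a unit vector annihilated by the other rows and measurable with respect to them. Since $|\mathbf n_j|^2\le\eta^2\wt H^{(a)}_{jj}$, Proposition \ref{prop:entry}(ii) gives $\|\mathbf n\|_\infty\prec N^{-1/2}$. It also gives $\eta^2H_{aa}\prec N^{-1}$, while Lemma \ref{lem:det}(v) gives $\eta^2H_{aa}\le\eta^2/|y\mathbf n|^2$. Distinguish whether $\sqrt N|y\mathbf n|\le N^{-\delta/2}$. By \eqref{eq:ball2},
\[
\E\,\eta^2H_{aa}\le N^{-1-\delta/2+o(1)}+N^{1+\delta}\eta^2=N^{-1-\delta/2+o(1)}.\qedhere
\]
\end{proof}

Since $\epsilon$ can be taken arbitrarily small, \eqref{eq:Slaw} and Lemma \ref{lem:reg} prove Theorem \ref{thm3}. They prove the same statement for the Gauss-divisible matrices of Lemma \ref{lem:reg} that are admissible for every fixed $\epsilon$ and large $N$. With $R=1$ they show that $\Xi_N(f)\prec1$ for all these matrices.

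\section{Proof of Theorem \ref{thm1}}
Let $n=\lfloor N^{3/5}\rfloor$ and $R=N^{1/100}$. In this section an event is \emph{likely} if its complement has probability $O(N^{-c})$ for some $c>0$.

For $L\ge1$, the singular values of $A-z$ that exceed $L\eta$ contribute at most $2g^A_z(L\eta)/L$ to $g^A_z(\eta)$, and each of the others contributes at most $(N\eta)^{-1}$. Take $L$ to be a large constant and $\eta$ a large multiple of $n/N$. By A1, it is likely that the $n$ smallest singular values of $A-z$ are at most $Cn/N$.

Let $U$ and $U'$ be the $N\times n$ matrices, over $\F$, of the corresponding left and right singular vectors. Complete $U$ to a unitary matrix $(U,U_\perp)$ over $\F$. Put $Y_\perp=U_\perp^*(Y-z)$. Then
\[
U^*\Big(Y-z-\frac\zeta{\sqrt N}\Big)=\sqrt{\frac tN}\,\big(Z+J(\zeta)\big),\qquad J(\zeta)=\sqrt{\frac Nt}\,U^*\Big(A-z-\frac\zeta{\sqrt N}\Big),
\]
where $Z$ is an $n\times N$ matrix of standard $\F$-Gaussians independent of $(A,Y_\perp)$.

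Let the columns of $F_0$ be an orthonormal basis over $\F$ of the $n$-dimensional kernel of $Y_\perp$. Define
\[
T=N^{-1/2}Y_\perp^*(Y_\perp Y_\perp^*)^{-1}U_\perp^*,\qquad F(\zeta)=(1-\zeta T)^{-1}F_0,\qquad F_1=TF_0 .
\]
We have $U_\perp^*(Y-z-\zeta/\sqrt N)=Y_\perp(1-\zeta T)$. For $|\zeta|<1/\|T\|$, the columns of $F(\zeta)$ therefore span the kernel of this matrix. Multiplying on the right by $(1-\zeta T)^{-1}$ makes $Y-z-\zeta/\sqrt N$ block triangular, so
\begin{equation}\label{eq:factor}
\det\Big(Y-z-\frac\zeta{\sqrt N}\Big)=\mathrm{const}\cdot\det(1-\zeta T)\,\det\big[(Z+J(\zeta))F(\zeta)\big]
\end{equation}
with a non-zero constant. The range of $T$ is orthogonal to that of $F_0$. Hence $F(\zeta)-F_0=\zeta(1-\zeta T)^{-1}F_1$ is orthogonal to $F_0$, and $F(\zeta)^*F(\zeta)\ge1$.

The choice of $n$ makes both $T$ and $J$ negligible.

\begin{lemma}\label{lem:geom}
It is likely that $\|T\|\le N^{-9/100}$ and $\sup_{|\zeta|\le R}\|J(\zeta)F(\zeta)\|_{\HS}^2\le nN^{-1/6}$.
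\end{lemma}
\begin{proof}
Condition on $A$. Split the rows of $Y_\perp$ into at most $N/n$ groups of size $l\le n$. The corresponding diagonal block of $(Y_\perp Y_\perp^*)^{-1}$ is $(N/t)(VV^*)^{-1}$. Here $\sqrt{t/N}\,V$ is the restriction of the group to the kernel of the other rows. Given those rows, $V=V_0+V_1$, where $V_0$ is deterministic and $V_1$ is an $l\times(l+n)$ matrix of standard $\F$-Gaussians.

Except with probability $e^{-cn}$ we have $\|V_1\|\le5\sqrt n$. Then a unit vector $x$ with $\|x^*V\|\le c_1\sqrt n$ lies in the unit ball of the norm $\max(\|x\|,\|x^*V_0\|/(6\sqrt n))$. Let $d=\dim_\R\F$. The unit vectors in this ball have a $c_1$-net, in this norm, of size at most $(3/c_1)^{dl}$. Some point $y$ of the net then has $\|y^*V\|\le12c_1\sqrt n$. For each $y$ this has probability at most $(Cc_1)^{d(l+n)}$. For small $c_1$ we conclude that $VV^*\ge c_1^2n$ except with probability $Ce^{-cn}$.

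The norm of a positive matrix is at most the sum of the norms of its diagonal blocks. Hence $\|T\|^2\le CN/(tn^2)\le CN^{-19/100}$.

Next let $x$ be a column of $U$ or $U'$, and let $\eta=C_1n/N$. The Schur complement formula gives
\[
\eta^2x^*(Y_\perp^*Y_\perp+\eta^2)^{-1}x=(1+y^*H'y)^{-1},\qquad y=Y_\perp x,\quad H'=(Y_\perp(1-xx^*)Y_\perp^*+\eta^2)^{-1}.
\]
Given $A$, the vector $y$ is Gaussian with variance $t/N$ and independent of $H'$. By interlacing, $\tr H'\ge\tr H_z(\eta)-n/\eta^2$. On the event in A1 this is at least $cN/(2\eta)$, if $C_1$ is large. By \eqref{eq:ball1} it is likely that $y^*H'y\ge ct/\eta$ for all $2n$ choices of $x$.

A unit vector $b$ in the range of $F(\zeta)$ satisfies $\|Y_\perp b\|\le R/\sqrt N\le\eta$. By Cauchy--Schwarz,
\[
|x^*b|^2\le2\eta^2x^*(Y_\perp^*Y_\perp+\eta^2)^{-1}x\le Cn/(Nt).
\]
Each row of $\sqrt{t/N}\,J(\zeta)$ is a combination of two of the vectors $x^*$ with coefficients $O(n/N)$, and $\|F(\zeta)\|\le2$. Therefore
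\[
\|J(\zeta)F(\zeta)\|_{\HS}^2\le C\,\frac Nt\cdot n\cdot\frac{n^2}{N^2}\cdot\frac n{Nt}\le CnN^{-18/100}.\qedhere
\]
\end{proof}

The density of the limit will be $\sigma/\pi$, where $\sigma=\|F_1\|_{\HS}^2$. We identify $\sigma$ by counting eigenvalues.

\begin{lemma}\label{lem:sigma}
For every fixed $\epsilon>0$ it is likely that $|\sigma-1|\le\epsilon$.
\end{lemma}
\begin{proof}
We first show that if $O$ is a deterministic $N\times n$ complex isometry and $M$ is deterministic with $\|M\|_{\HS}^2\le n$, then
\begin{equation}\label{eq:logdet}
\E|\chi|\le C\log n,\qquad \chi=\log|\det(ZO+M)|^2-\log n! .
\end{equation}
Order the rows so that the norms of the rows of $M$ decrease. Row $i$ of $M$ then has squared norm at most $n/i$. Write $|\det(ZO+M)|^2=\prod_id_i$, where $d_i$ is the squared distance of row $i$ from the span of the earlier rows. This span has codimension $j=n+1-i$. Given the earlier rows, $\E d_i\le j+n/i$. Since $n/(ij)\le1/i+1/j$, we get $\E e^\chi\le Cn^2$, and so $\E\chi_+\le C\log n$.

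By Anderson's inequality, the conditional mean of $\log d_i$ can only decrease if we drop row $i$ of $M$. Then $d_i=\sum_a\theta_a\mathbf g_a^2$, with independent standard real Gaussians $\mathbf g_a$, $\theta_a\in[0,1]$ and $\sum_a\theta_a=j$. The mean of the logarithm is concave in $\theta$, so it is least when all $\theta_a$ are $0$ or $1$. In that case it is at least $\log j-2/j$. Thus $\E\chi\ge-C\log n$, and \eqref{eq:logdet} follows.

Condition on $(A,Y_\perp)$ in the event of Lemma \ref{lem:geom}. For $|\zeta|\le R$ write $F(\zeta)=O(F^*F)^{1/2}$, and apply \eqref{eq:logdet} with $M=J(\zeta)O$. Since $\|F_1\|\le\|T\|$,
\[
\log\det F(\zeta)^*F(\zeta)=\sigma|\zeta|^2\big(1+O(R\|T\|)\big).
\]
By \eqref{eq:factor}, $\log|\det(Y-z-\zeta/\sqrt N)|^2$ is the sum of this term, a harmonic function, and an error of conditional $L^1$ norm $O(\log N)$. By Girko's formula and Markov's inequality, it is likely that
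\[
\Xi_N(f^0_R)=\sigma R^2\big(1+O(N^{-8/100})\big)+O(R).
\]
Now use A2.
\end{proof}

Fix $r>0$ and write
\[
(Z+J(\zeta))F(\zeta)=Z_0+V(\zeta),\qquad Z_0=ZF_0,\qquad V(\zeta)=\zeta ZF_1+V'(\zeta),
\]
where $V'(\zeta)=\zeta^2ZT(1-\zeta T)^{-1}F_1+J(\zeta)F(\zeta)$. Given $(A,Y_\perp)$, the matrix $Z_0$ is a standard $n\times n$ Gaussian matrix. It is independent of $V$, because $F(\zeta)-F_0$ is orthogonal to $F_0$. By the last two lemmas it is likely that
\begin{equation}\label{eq:V}
\|ZF_1\|_{\HS}^2\le3n,\qquad \sup_{|\zeta|\le3r}\|V'(\zeta)\|_{\HS}^2\le nN^{-1/10}.
\end{equation}
For the first bound use Chebyshev's inequality. For the second use $\E\|ZP\|_{\HS}^2=n\|P\|_{\HS}^2$, Markov's inequality and the mean value inequality for analytic functions.

Write $Z_0=n^{-1/2}O_1\diag(a_1,\dots,a_n)O_2$ with $a_1\le\dots\le a_n$. We may take $O_1,O_2$ to be independent Haar matrices over $\F$, independent of $a$ and of $V$. Put $\wt V=\sqrt n\,O_1^*VO_2^*$. By \eqref{eq:factor}, the points of $\Xi_N$ in $|\zeta|\le3r$ are the zeros of
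\[
\varphi(\zeta)=\det\big(1+\diag(a)^{-1}\wt V(\zeta)\big)=\sum_{I\subset\{1,\dots,n\}}\det\wt V_{II}(\zeta)\prod_{j\in I}a_j^{-1}.
\]
Let $\E_O$ denote expectation over $O_1,O_2$. The law of $\wt V$ is invariant under changing the signs of rows, so distinct principal minors are orthogonal. It is also invariant under separate permutations of the rows and of the columns. Let $|I|=m$ and $\|V(\zeta)\|_{\HS}^2\le bn/e^2$. The Cauchy--Binet formula and the inequality $n!/(n-m)!\ge(n/e)^m$ give
\begin{equation}\label{eq:minor}
\E_O|\det\wt V_{II}|^2=\frac{n^m\,e_m(VV^*)}{\binom nm^2}\le\frac{n^m\|V\|_{\HS}^{2m}}{m!\binom nm^2}\le m!\,b^m .
\end{equation}
Here $e_m$ is the $m$-th elementary symmetric function of the eigenvalues. On the event \eqref{eq:V} we may take $b$ to be a constant for $|\zeta|\le3r$, and $b=e^2N^{-1/10}$ at $\zeta=0$.

Let $\Lambda_L=\max_{j>L}j/a_j$. By \eqref{eq:szarek}, the moments of $\Lambda_L$ of order less than $(L+1)^2$, and all moments of $\log^+a_1^{-1}$, are bounded uniformly in $n$. Since $\prod_{j\ge1}(1+x^2/j^2)=\sinh(\pi x)/(\pi x)$,
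\begin{equation}\label{eq:em}
e_m(\diag(a)^{-2})\le(\pi\Lambda_0)^{2m}/(2m+1)! .
\end{equation}

\paragraph{Moments.} It is likely that $\Lambda_0\le N^{1/40}$. Then \eqref{eq:minor} and \eqref{eq:em} give $\E_O|\varphi(0)-1|^2\le CN^{-1/20}$. So it is likely that $|\varphi(0)|\ge\frac12$. Let $\mc E_N$ be the intersection of this event, the event of Lemma \ref{lem:geom} and \eqref{eq:V}. On the event \eqref{eq:V}, for $|\zeta|\le3r$,
\[
\E_O|\varphi(\zeta)|^2\le\Psi:=\int_0^\infty e^{-y}\prod_j(1+bya_j^{-2})\,dy .
\]
The factors with $j>L$ have product at most $e^{\pi\Lambda_L\sqrt{by}}$. Hence
\[
\log\Psi\le C_{L}(1+\Lambda_L^2+\log^+a_1^{-1}).
\]
Taking $L$ large in terms of $p$ shows that $\log\Psi$ is bounded in $L^p$. By Jensen's formula and the mean value inequality, on $\mc E_N$ the number of zeros in $|\zeta|\le r$ is at most
\[
C+C\log\Psi+C\log^+\Big(\Psi^{-1}\int_{|\zeta|\le3r}|\varphi|^2\Big).
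\]
The argument of the last logarithm has bounded mean on $\mc E_N$. This proves \eqref{eq:UI}.

\paragraph{The limit.} Let $\varphi_L$ be the part of the sum defining $\varphi$ in which $I\subset\{1,\dots,L\}$. By \eqref{eq:minor} and \eqref{eq:em}, on the event \eqref{eq:V},
\[
\E_O|\varphi(\zeta)-\varphi_L(\zeta)|^2\le\frac{\Lambda_0^2}L\sum_{m\ge1}m!\,b^m\frac{(\pi\Lambda_0)^{2m-2}}{(2m-1)!}.
\]
The series converges and $\Lambda_0$ is tight. Thus $\sup_{|\zeta|\le2r}|\varphi-\varphi_L|\to0$ in probability, as $N\to\infty$ and then $L\to\infty$.

Fix $L$ and consider the upper left $L\times L$ corner of $\wt V$. The contribution of $V'$ has squared Hilbert--Schmidt norm of $\E_O$-mean $L^2\|V'\|_{\HS}^2/n$, which tends to zero. Given $(A,Y_\perp,Z_0,O_1,O_2)$, the corner of $\sqrt n\,O_1^*ZF_1O_2^*$ has independent $\F$-Gaussian rows. Their covariance is the corner of $nO_2F_1^*F_1O_2^*$. Under Haar measure this corner has mean $\sigma1_L$, and its entries have variance at most $C\tr(F_1^*F_1)^2\le C\sigma\|T\|^2$. By Lemma \ref{lem:sigma}, the corner of $\wt V(\zeta)$ therefore converges in law to $\zeta W_L$, where $W_L$ is a standard $\F$-Gaussian matrix independent of $a$.

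Any subsequence has a further subsequence along which $(a_j^{-1})_{j\ge1}$ converges in law. Along it, $\varphi_L$ converges in law to $\det(1+\zeta\diag(a_j^{-1})_{j\le L}W_L)$ for every $L$. So $\varphi$ converges in law, locally uniformly, to a random entire function with value $1$ at the origin. By Hurwitz's theorem $\Xi_N$ converges to its zero set.

The law of this limit depends only on $\F$ and the subsequence, and not on $A$, $t$ or $z$. An $\F$-Ginibre matrix is the sum of two independent Gaussian matrices of half the variance. With this decomposition it satisfies A1 and A2 at $z=0$, by Proposition \ref{prop:entry} and Theorem \ref{thm3}. The limit is therefore $\Xi_\F$, and the theorem is proved.\qed

\section{Proof of Theorem \ref{thm2}}
It suffices to show that, for real $f_1,\dots,f_p\in C_c^\infty(\C)$,
\begin{equation}\label{eq:goal}
\E\prod_{l=1}^p\Xi_N(f_l)\to\E\prod_{l=1}^p\Xi(f_l).
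\end{equation}
Indeed, sums over distinct indices of product test functions are polynomials in linear statistics. General $f\in C_c(\C^k)$ follow by uniform approximation, and convergence in distribution follows by the method of moments.

Set $t=N^{-1/2000}$, $\delta=1/20000$ and $\eta_0=N^{-1-\delta}$, and define
\[
\mc O(Y)=\prod_{l=1}^pS_{\eta_0}(f_l).
\]
Let $A=D+N^{-1/2}(x_{ij})$, with $x_{ij}$ i.i.d.\ of law $\nu_t$. Let $Y_1=A+\sqrt t\,\Gamma$, where $\Gamma$ is an independent $\F$-Ginibre matrix.

\paragraph{Removing the Gaussian component.} By \eqref{eq:match1}, the laws $\mu$ and $\nu_t*\gamma_{t\ms I}$ differ by $O(t|f|_4)$ on test functions. Pass from $X$ to $Y_1$ one entry at a time; the intermediate matrices are admissible. By Proposition \ref{prop:S}, $S_{\eta_0}(f_l)\prec1$ for these matrices, even when one entry is replaced by an arbitrary number. By \eqref{eq:Sder}, the function $f(x)=\E\,\mc O(Y^{D_{ij}+x/\sqrt N})$ has $|f|_4\le CN^{-2+5\delta}$. Therefore
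\begin{equation}\label{eq:compare}
|\E\,\mc O(X)-\E\,\mc O(Y_1)|\le CtN^{5\delta}\to0 .
\end{equation}

\paragraph{The case $z\in\F$.} The matrices $A$ and $Y_1$ are admissible for every fixed $\epsilon$ and large $N$. So A1 follows from Proposition \ref{prop:entry}, and A2 from the last paragraph of Section \ref{sec:local}. Theorem \ref{thm1} shows that $\Xi_N(Y_1,z)\to\Xi_\F$ in distribution. Since $\Xi_N(f)\prec1$, the complement of $\mc E_N$ contributes $O(N^{-c})$ to every moment. Hence \eqref{eq:UI} gives uniform integrability, and \eqref{eq:goal} holds for $Y_1$.

By Lemma \ref{lem:reg}, $\E\,\mc O$ differs by $o(1)$ from the left side of \eqref{eq:goal}, both for $X$ and for $Y_1$. So \eqref{eq:goal} for $X$ follows from \eqref{eq:compare}.

\paragraph{The case $\F=\R$ and $z\notin\R$.} Let $t'=t^{20}=N^{-1/100}$. For $t-t'\le u\le t$ let $Y(u)=A+\Gamma_u$, where $\Gamma_u$ is the Gaussian matrix of Section \ref{sec:gauss} with $v=t$. These matrices are admissible, and $Y(t)=Y_1$ in law. At the other end,
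\[
Y(t-t')=\big(A+\sqrt{t-t'}\,\Gamma\big)+\sqrt{t'}\,\Gamma'
\]
in law, with $\Gamma'$ an independent complex Ginibre matrix. The bracket is admissible too. As in the previous case, Theorem \ref{thm1} over $\C$ shows that $\E\,\mc O(Y(t-t'))$ converges to the right side of \eqref{eq:goal} with $\Xi=\Xi_\C$. It remains to prove that
\begin{equation}\label{eq:last}
\E\,\mc O(Y(t))-\E\,\mc O(Y(t-t'))\to0 .
\end{equation}

Let $c_0=c/2$, with $c$ from Proposition \ref{prop:entry}(i), and let $\eta_1=c_0t$. For $\eta,\eta'\in[\eta_1,1]$ consider $\Tr{\Im G_z(\eta)\,(\Im G_z(\eta'))^T}$. Its fourth derivatives in one entry are deterministically $O(N^{-1}t^{-6})$. So its expectation for $A$ differs by $O(N^{-1}t^{-6})$ from its expectation for the reference matrix of $A$. The latter is at most $N^{o(1)}$, by Lemmas \ref{lem:decor} and \ref{lem:small}(iii). By Lemma \ref{lem:det}(ii) and Markov's inequality, the event
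\[
\mc A=\Big\{g^A_z(\eta_1)\ge c,\ \ \Tr{|G^A_z(\eta_1)|\,|G^A_z(\eta_1)|^T}\le t^{-1/2}\Big\}
\]
has probability $1-O(t^{1/3})$. Since $\mc O\prec1$, its complement contributes $o(1)$ to \eqref{eq:last}.

Condition on $A\in\mc A$ and apply Section \ref{sec:gauss} with $B=A$ and $v=t$. Let $\mc W$ be a disc of radius $C/\sqrt N$ about $z$ that contains all the points $w$ entering $\mc O$. By Lemma \ref{lem:det}(iii), \eqref{eq:bulk} holds on $\mc W$, and $|M_j|\le2|G^A_z(\eta_1)|$. The projections $E_a$ commute with $|M_j|$, so Cauchy--Schwarz gives $\|u\ms K\|\le Ct^{1/2}$. Thus Lemma \ref{lem:decor} applies at the scale $N^{-1+\delta}t^{-6}$. Using Lemma \ref{lem:det}(i) to descend to $\eta_0$, we get
\begin{equation}\label{eq:Kfinal}
\E\Big[1_{\mc A}\Tr{|G_{w_1}(\eta_0)|\,|G_{w_2}(\eta_0)|^T}\Big]\le N^{5\delta}t^{-15},\qquad w_1,w_2\in\mc W .
\end{equation}

Let $\partial_{ij}$ be the holomorphic derivative in the $(i,j)$ entry. Gaussian integration by parts gives
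\[
\frac d{du}\E[1_{\mc A}\mc O(Y(u))]=\frac1N\Re\sum_{i,j}\E[1_{\mc A}\,\partial_{ij}^2\mc O].
\]
We have $\partial_{ij}L_w=(G_w)_{N+j,i}$ and $\partial_{ij}^2L_w=-(G_w)_{N+j,i}^2$. So the right side is a finite sum of expectations of products of factors $S_{\eta_0}(f_l)\prec1$ with an integral, over $w_1,w_2\in\mc W$ and against a measure of bounded mass, of
\[
\frac1N\sum_{i,j}(G_{w_1})_{N+j,i}(G_{w_2})_{N+j,i}=2\Tr{G_{w_1}E_1G_{w_2}^TE_2}.
\]
The modulus of this is at most $2\Tr{|G_{w_1}||G_{w_2}|^T}$. By \eqref{eq:Kfinal}, the derivative is $O(N^{6\delta}t^{-15})=O(t^{-16})$. Integrating over an interval of length $t^{20}$ proves \eqref{eq:last}, and with it the theorem.\qed

\end{document}
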